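\documentclass[11pt]{article}
\usepackage{amsfonts,latexsym,amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{On generic regularity and continuation of\\ equivariant heat flow of harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
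We study the heat flow of harmonic maps from the unit disc into $S^2$ for equivariant data of arbitrary size. We prove that the data which blow up in finite time lie in countably many Lipschitz hypersurfaces, so that a generic solution is smooth for all time. We also prove that the solution map extends continuously, and hence uniquely, from the generic data to all data. The extension restores each bubble at the instant it collapses, and so it differs from Struwe's solution whenever a singularity occurs. The instability of blow-up and the restoration of the bubble were predicted by van den Berg and Williams. As a corollary, suitable weak solutions are unique exactly for those data that do not blow up.
\end{abstract}

\section{Introduction}

A weak solution of a geometric evolution equation has to make a choice at each singularity. Two questions therefore lie behind the uniqueness problem: how often singularities occur, and which continuation is the right one. In this paper we answer both for the equivariant heat flow of harmonic maps into the round sphere in the critical dimension two.

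Let $B_r\subset\R^2$ be the disc of radius $r$ about the origin, and let $B=B_1$. The heat flow of harmonic maps for $u:B\times[0,\infty)\to S^2$ is
\begin{equation}\label{flow}
\begin{cases}
\partial_tu-\Delta u=|\nabla u|^2u &\text{in } B\times(0,\infty),\\
u=u_0&\text{on } (B\times\{0\})\cup(\partial B\times(0,\infty)).
\end{cases}
\end{equation}
We write $e(u)=\frac12|\nabla u|^2$ and $E(u)=\int_Be(u)$. Struwe \cite{S85} and Chang \cite{Chang} constructed a global weak solution, which discards the concentrated energy at each of its finitely many singular points. We call it {\it Struwe's solution}. Chang-Ding-Ye \cite{CDY} showed that singularities do occur. Freire \cite{Freire} proved that Struwe's solution is the only one whose energy is nonincreasing at every time, while Bertsch-Dal Passo-van der Hout \cite{BDH} and Topping \cite{T02} found other solutions, in which a bubble is attached later.

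After Coron's examples \cite{Coron} in higher dimensions, Struwe \cite{S96} asked for a class of maps in which the flow has a unique solution, and proposed his monotonicity formula as a criterion. Huang-Wang \cite{HW} proved uniqueness for solutions of small renormalized energy. For singular initial data in dimensions $n\ge3$, counterexamples were given by Germain-Rupflin \cite{GR}, Germain-Ghoul-Miura \cite{GGM} and Li \cite{Li}. For weak solutions, the monotonicity formula is usually derived from the conditions
\begin{equation}\label{suitable}
\partial_te(u)+|\partial_tu|^2\le{\rm div}(\partial_tu\cdot\nabla u),\qquad
\partial_i\big(\partial_iu\cdot\partial_ju-e(u)\delta_{ij}\big)=\partial_tu\cdot\partial_ju,
\end{equation}
see \cite{CLL,Feldman}. We call a weak solution {\it suitable} if it satisfies (\ref{suitable}) in the sense of distributions, and $E(u(t))\le E(u(s))\le E(u_0)$ for almost all $s<t$.

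A map into $\R^3=\C\times\R$ is {\it equivariant} if it has the form
\begin{equation}\label{equi}
u(re^{i\theta})=\big(e^{i\theta}w(r),\,h(r)\big),\qquad w(r)\in\C,\ h(r)\in\R,
\end{equation}
and {\it corotational} if $w$ is real. The flow preserves both classes. In the corotational class it is a scalar equation with a comparison principle, and blow-up is a stable phenomenon: see \cite{CDY}, the asymptotics of van den Berg-Hulshof-King \cite{BHK}, and the theorem of Rapha\"el-Schweyer \cite{RS}. In the equivariant class the flow is a system, and the bubble is free to rotate. On the basis of formal asymptotics and numerics, van den Berg-Williams \cite{BW} predicted that this changes the picture completely. Blow-up should have codimension one, and in nearby solutions the bubble should turn quickly and expand again. They suggested that the natural continuation is therefore to reattach the bubble. A related instability appears in the work of Merle-Rapha\"el-Rodnianski \cite{MRR} on Schr\"odinger maps.

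The closest rigorous result that we know is due to D\'avila-del Pino-Wei \cite{DPW}. Without any symmetry, they constructed particular blow-up solutions, showed that this blow-up persists on a manifold of codimension one, and built a continuation by reverse bubbling. Such a construction does not show that the other solutions are regular. The recent works \cite{SW,HLS,RWW} describe singularities in considerable generality, but do not address their stability.

To state our results, we fix an equivariant boundary map $(e^{i\theta}w_b,h_b)$ into $S^2$ that is not constant, that is, $w_b\ne0$. Let $\cX$ be the set of equivariant maps in $H^2(B,S^2)$ with this boundary value. For $u_0\in\cX$, let $T(u_0)\in(0,\infty]$ be the lifespan of the classical solution, and set
$$\cB=\{u_0\in\cX:\ T(u_0)<\infty\}.$$
This set is not empty by \cite{CDY}. Let $\cU$ be the set of nowhere vanishing equivariant maps in $H^2(B,\R^3)$ with the same boundary value. It is open in an affine Hilbert space, and $\Pi(v)=v/|v|$ retracts it smoothly onto $\cX$. A {\it Lipschitz hypersurface} is the graph of a Lipschitz function over a closed hyperplane, in some complementary direction.

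Our first theorem says that blow-up is exceptional.

\begin{theorem}\label{generic}
The set $\Pi^{-1}(\cB)$ is contained in a countable union of Lipschitz hypersurfaces. The set $\cX\setminus\cB$ of data with global smooth solutions is a dense $G_\delta$ subset of $\cX$. Moreover, for every $u_0\in\cX$ there are smooth equivariant maps $\psi$, vanishing on $\partial B$ and arbitrarily small in $C^\infty(\overline B)$, such that $\Pi(u_0+\psi)\notin\cB$.
\end{theorem}

Since global smooth solutions are dense, at most one way of continuing the flow can depend continuously on the data. Our second theorem says that there is one.

\begin{theorem}\label{continuation}
There is a unique continuous map $u_0\mapsto\bar u$ from $\cX$ to $C_{\rm loc}([0,\infty),L^2(B))$ that gives the classical solution when $u_0\notin\cB$. For every $u_0\in\cX$,\\
(i) $\bar u$ is a suitable weak solution of (\ref{flow}), with equality in (\ref{suitable});\\
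(ii) $\bar u$ is smooth on $\overline B\times(0,\infty)$ except at finitely many points $(0,T_k)$; and\\
(iii) for every $t$ different from the $T_k$,
$$E(\bar u(t))+\int_0^t\int_B|\partial_t\bar u|^2=E(u_0).$$
If $u_0\in\cB$, then $\bar u$ is not Struwe's solution. In particular, Struwe's solution depends discontinuously on the data at every point of $\cB$.
\end{theorem}

This exhibits a class with existence, uniqueness and continuous dependence, namely the limits of smooth solutions. It also decides the uniqueness question for suitable solutions.

\begin{corollary}\label{unique}
Let $u_0\in\cX$. Then (\ref{flow}) has exactly one suitable weak solution, equivariant or not, if and only if $u_0\notin\cB$.
\end{corollary}

There are three main ideas in the proofs.\\
(i) Near a singularity we use the unknown $y=rw/(1+h)$, which is constant on an exact bubble. Its value $P(t)=\lambda(t)e^{i\varphi(t)}$ at the origin records the scale and the phase of the bubble. An $\epsilon$-regularity theorem shows that $y$ stays Lipschitz up to the singular time.\\
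(ii) Although the flow is a system, all real linear combinations of $\re w$ and $\im w$ solve the same scalar linear equation. Sturm's theorem then shows that $\varphi$ has bounded variation and that $\lambda$ is essentially monotone. This replaces any knowledge of the blow-up rate.\\
(iii) The component of a variation of $y$ perpendicular to $P$ obeys a maximum principle. The component along $P$ obeys a weighted $L^1$ estimate, because of an exact cancellation. Hence a perpendicular displacement of $P$ survives while $\lambda\to0$, and makes $P$ miss the origin.

\begin{remark}{\rm
i) There is no assumption on the size of the data, the number of bubbles, or the rate. We prove along the way that every singularity consists of a single bubble with a limiting phase. In the corotational class, the absence of bubble trees is due to van der Hout \cite{Hout}, and intersection arguments were also used in \cite{AHM}.\\
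ii) The energy of $\bar u$ drops by $4\pi$ at the single instant $T_k$. Thus $\bar u$ satisfies the localized monotonicity formula on all time slices but finitely many, and there is no conflict with Freire's theorem.\\
iii) Theorem \ref{generic} implies that no blow-up solution with data in $\cX$ is stable, whether or not the perturbations are required to be symmetric. We do not prove generic regularity for arbitrary non-equivariant data, and we do not treat constant boundary values.}
\end{remark}

The paper is organized as follows. In \S2 we prove the $\epsilon$-regularity theorem for $y$, and in \S3 we estimate its variations. In \S4 we describe an arbitrary singularity. Theorem \ref{generic} is proved in \S5. Theorem \ref{continuation} and Corollary \ref{unique} are proved in \S6.

\section{$\epsilon$-regularity Theorem}

From now on, solutions are equivariant and have energy at most $E_0$. By the standard semilinear theory, a classical solution belongs to $C([0,T),H^2)$, is smooth for $t>0$, and has $\partial_tu\in L^2_{\rm loc}([0,T),H^1_0)$. The lifespan is lower semicontinuous. For $0<t<T(u_0)$, the map $u_0\mapsto u(t)$ is smooth into every $C^k(\overline B)$.

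We have $h(0,t)=\pm1$, and after a reflection we assume $h(0,t)=-1$. By symmetry, a disc of radius $\rho\le|x|/2$ about $x$ carries energy at most $CE_0\rho/|x|$. The small energy estimates of \cite{S85,Chang} therefore give
\begin{equation}\label{outer}
|\nabla^ku|(x,t)\le C(k,E_0)\min\{|x|,\sqrt t\}^{-k}.
\end{equation}
In particular, only the origin can be singular.

Let $D$ be the covariant derivative along $u$, and put $Q=\partial_1u-u\times\partial_2u$. Direct computation gives $D_1Q+u\times D_2Q=\partial_tu$ and
\begin{equation}\label{Qeq}
D_tQ=D_iD_iQ+\tfrac12\big(|Q|^2-|\nabla u|^2\big)Q.
\end{equation}
For a cut-off function $\chi\ge0$, the first identity yields
\begin{equation}\label{Qenergy}
\Big|\frac{d}{dt}\int\frac12\chi^2|Q|^2+\int\chi^2|\partial_tu|^2\Big|\le C\int\chi|\nabla\chi||Q||\partial_tu|.
\end{equation}
The use of this half of the gradient goes back to \cite{T97,GGT,LY}. The next lemma is known, see \cite{SW}.

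\begin{lemma}\label{Qreg}
There is $\epsilon_0=\epsilon_0(E_0)>0$ such that if $u$ is smooth on $B_R\times[t_1,t_2)$, $t_2-t_1\le\epsilon_0R^2$, and $\int_{B_R}|Q|^2(t_1)\le\epsilon_0$, then $|Q|^2\le C/(t-t_1)$ on $B_{R/4}\times(t_1,t_2)$.
\end{lemma}
\pf By (\ref{Qenergy}), $\int_{B_{R/2}}|Q|^2\le C(1+E_0)\epsilon_0$ on $[t_1,t_2)$. By (\ref{Qeq}), $(\partial_t-\Delta)|Q|^2\le|Q|^4$. The usual point-picking argument and the mean value inequality give the bound. \qed

Let $\pi(u)=(u^1+iu^2)/(1+u^3)$ be the stereographic projection. Where it is defined, set
$$y=\frac{rw}{1+h},\qquad S=r^2+|y|^2,\qquad g=\frac{y_r}{r}.$$
Then $\pi(u)=e^{i\theta}y/r$ and $1+h=2r^2/S$. On the positive $x_1$-axis we have $g=d\pi_u(Q)$, so that
\begin{equation}\label{Qg}
|Q|=2r^2|g|/S.
\end{equation}
The flow becomes
\begin{equation}\label{yeq}
y_t=y_{rr}+\Big(\frac3r-\frac{4r}{S}\Big)y_r-\frac{2\bar y\,y_r^2}{S}.
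\end{equation}
Differentiating, we obtain
\begin{equation}\label{geq}
g_t=\cA g-Ug+\mathcal N,\qquad
\cA=\partial_r^2+\Big(5-\frac{4r^2}{S}\Big)\frac1r\partial_r,\qquad U=\frac{8|y|^2}{S^2},
\end{equation}
where
$$\mathcal N=\frac{8r^2\re(\bar yg)g-4|y|^2\bar yg^2+4r^2\re(\bar yg)\bar yg^2}{S^2}-\frac{2r^2|g|^2g+4r\bar ygg_r}{S}.$$

The point of the following theorem is that $K$ does not depend on the scale of the bubble.

\begin{theorem}\label{yreg}
For every $C_0$ there are $r_*,K>0$, depending only on $C_0$ and $E_0$, with the following property. Suppose that $r_0\le r_*$, that $u$ is smooth with $|Q|\le C_0$ on $B_{2r_0}\times[t-4r_0^2,t]$, and that $h(r_0,t)>0$. Then $y(\cdot,t)$ is a smooth function of $r^2$ on $[0,r_0]$, $y(0,t)\ne0$, and at time $t$
\begin{equation}\label{gbound}
|g|+S|g_r|/r\le K\qquad\text{on }[0,r_0].
\end{equation}
\end{theorem}
\pf Let $\rho$ be the largest zero of $h(\cdot,t)$ in $(0,r_0)$. Then $|y|\le r$ on $[\rho,r_0]$ and $|y(\rho)|=\rho$. On $[0,\rho]$ consider $z=1/y=\bar w/(r(1-h))$, which is smooth and even near $r=0$. By (\ref{Qg}), $|z_r|=|Q|(1+r^2|z|^2)/(2r)$. If $r_*$ is small, integration inwards from $\rho$ gives
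$$r|z|\le2,\qquad |z|\le\rho^{-1}+3C_0\log(\rho/r).$$
Since $|\nabla u|\le C(|Q|+|z|)$, the energy of $u(t)$ on $B_{\delta\rho}$ is as small as we wish for a fixed small $\delta$. By (\ref{Qenergy}), $\int_{t-\rho^2}^t\int_{B_\rho}|\partial_tu|^2\le C\rho^2$. The local energy identity then shows that the energy on $B_{\delta\rho/2}$ is small throughout $[t-\delta^2\rho^2,t]$. The small energy estimates, (\ref{outer}), and linear estimates for (\ref{Qeq}) give, at time $t$ and for $r\le r_0$,
$$|\nabla^ku|+|\nabla^kQ|\le C_k(r+\rho)^{-k}.$$
Since $g=d\pi_u(Q)$, this proves (\ref{gbound}) on $[\rho,r_0]$.

On $[0,\rho]$ we have $rz_r=d(1/\pi)_u(Q)$. This function is even, vanishes at $0$, and has $k$-th derivative $O(\rho^{-k})$. Hence $|z_r|\le Cr\rho^{-2}$ and $|(z_r/r)_r|\le Cr\rho^{-4}$. In particular $|z-z(\rho)|\le C$, so $|y|$ is comparable to $\rho$. Now (\ref{gbound}) follows from $g=-y^2z_r/r$. \qed

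\section{Estimates near a bubble}

We write
$$y(0,t)=P(t)=\lambda(t)e^{i\varphi(t)},\qquad L(t)=\log\frac1{\lambda(t)}.$$
Fix $K\ge1$ and $r_0\le\frac1{10}$. We say that a solution satisfies (H) on a time interval $I$ of length at most $r_0^2$ if
\begin{equation}
\text{$y$ is smooth on $[0,r_0]\times I$, \ (\ref{gbound}) holds, \ and \ $0<\lambda\le r_0^2$.}\tag{H}
\end{equation}
The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $K$, $r_0$, $E_0$ and a positive lower bound for $t$, but never on $\lambda$. Set
$$d^2=r^2+\lambda^2,\qquad m=\frac{r^3}{d^4},\qquad M(r)=\int_0^rm,\qquad \cL f=\frac1m(mf_r)_r=f_{rr}+\Big(\frac3r-\frac{4r}{d^2}\Big)f_r.$$
The operator $\cL$ obeys the maximum principle, being a Laplacian with drift on radial functions in $\R^4$. We have $M\lesssim L$, $M\lesssim r^2/\lambda^2$, and $M(r)=\log(r/\lambda)+O(1)$ for $r\ge\lambda$. From (H) and (\ref{yeq}),
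$$|y-P|\lesssim r^2,\qquad S\approx d^2,\qquad |S-d^2|\lesssim r^2(\lambda+r^2),\qquad |y_t|\lesssim1,\qquad |P'|=4|g(0,t)|\le4K,$$
and
\begin{equation}\label{ylin}
y_t=\cL y+O(\lambda+r^2).
\end{equation}

By a {\it variation} $\zeta$ we mean either\\
(a) the derivative of $y$ in the direction of an equivariant solution $\psi$ of the linearized flow; or\\
(b) a difference $y-\tilde y$, where $\tilde u$ also satisfies (H) and $|P-\tilde P|\le\lambda/2$. In this case $\psi=u-\tilde u$.\\
In case (a), linearizing (\ref{yeq}) gives
\begin{equation}\label{zeq}
\zeta_t=\cL\zeta+\frac{8r^2}{d^4}\re(\bar P\zeta)\,g+O\Big(|\zeta|+\frac{\lambda+r^2}{r}|\zeta_r|\Big).
\end{equation}
In case (b) the same equation holds, with the second term replaced by $O(\lambda r^2d^{-4}|\tilde g||\zeta|)$.

On $\{r\ge r_0/4\}$, the field $\psi$ solves a linear parabolic system whose coefficients are controlled by (\ref{outer}), and it vanishes at $r=1$. Thus, if $X$ bounds $|\zeta|$ on $[0,r_0/2]\times[t_0,t]$ and also bounds $\|\psi(t_0)\|_{C^2(\{r\ge r_0/4\})}$, then
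\begin{equation}\label{far}
|\zeta|\lesssim X\ \text{ on }[0,r_0]\times[t_0,t],\qquad |\zeta(r_0/2,t)-\zeta(r_0/2,t_0)|\lesssim X\sqrt{t-t_0}.
\end{equation}
For differences, (\ref{far}) does not need the condition $|P-\tilde P|\le\lambda/2$.

\begin{lemma}\label{grad}
Assume (H) on $[t_0,t']$, and let $\zeta$ be a variation with $|\zeta|\le X$ on $[0,r_0]\times[t_0,t']$. Then for $r\le r_0/2$,\\
(i) $|\zeta_r|\lesssim Xr/\min\{\lambda,t-t_0\}$; and\\
(ii) if $|\zeta_r|\le Xr$ at time $t_0$, then $|\zeta_r|\lesssim Xr/(\lambda+r^2)$.\\
Moreover,\\
(iii) if $f_t=f_{rr}+(3/r-2S_r/S)f_r$ and $|f|\le X$ on the same set, then $|f_r|\lesssim Xr/(t-t_0)$ for $r\le r_0/2$.
\end{lemma}
\pf Put $\gamma=\zeta_r/r$. Let $\varrho=\min\{\lambda,t-t_0\}$ in case (i) and $\varrho=\lambda$ in case (ii). Let $N$ be the supremum of $\varrho|\gamma|$ over $[0,r_0/2]\times[t_0,t']$, which is finite by smoothness. We claim that $N\lesssim X$.

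Fix $t$, and put $s_0=\max\{t_0,t-c\varrho(t)\}$ and $R=\epsilon\sqrt{\varrho(t)}$. Here $c$ is so small that $\varrho$ and $\lambda$ vary by a factor of at most $2$ on $[s_0,t]$, and $\epsilon^2\ll c$ will be chosen. Apply the local gradient estimate to (\ref{zeq}) on parabolic cylinders of radius $R/2$, cut off at time $t_0$ in case (ii). This gives
\begin{equation}\label{lateral}
|\gamma|\lesssim XR^{-2}\qquad\text{on }[R,r_0/2]\times[s_0,t].
\end{equation}

For $r\le R$ we have $|y|\approx\lambda$. By (\ref{gbound}), the derivative of the right side of (\ref{geq}) with respect to $y$ is $O(|y|S^{-2}+S^{-1})=O((1+U)/\lambda)$. The derivatives of $\mathcal N$ with respect to $g$ and $g_r$ are $O(1+\sqrt U)$ and $O(1)$. Hence, for both kinds of variation,
$$\gamma_t=\cA\gamma-U\gamma+O\big((1+\sqrt U)|\gamma|+|\gamma_r|+(1+U)X/\lambda\big).$$
It follows that
\begin{equation}\label{gamma}
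(\partial_t-\cA+U-C)|\gamma|^2\le C(1+U)X^2\lambda^{-2}.
\end{equation}
Since $5-4r^2/S\ge1$, the function $\beta(r,s)=e^{-(s-s_0)/R^2}(2-r^2/R^2)$ satisfies $(\partial_s-\cA)\beta\ge0$. On $[0,R]\times[s_0,t]$ we compare $|\gamma|^2$ with
$$e^{C'(s-s_0)}\Big(C'X^2R^{-4}+\beta\sup_{r\le R}|\gamma(r,s_0)|^2\Big).$$
If $s_0=t_0$, we are in case (ii) and the last supremum is at most $X^2$. Otherwise $t-s_0=c\epsilon^{-2}R^2$. In either case, together with (\ref{lateral}), we get
$$\varrho(t)|\gamma(r,t)|\le C\epsilon^{-2}X+Ce^{-c/(2\epsilon^2)}N\qquad\text{for }r\le r_0/2.$$
Choosing $\epsilon$ small proves the claim, and hence (i). For (ii) we add the local gradient estimate on cylinders of radius $r/2$, which gives $r|\zeta_r|\lesssim X$.

In case (iii), $\gamma=f_r/r$ satisfies $\gamma_t=\cA\gamma-U\gamma+O((1+\sqrt U)|\gamma|+|\gamma_r|)$ on all of $[0,r_0]$. So (\ref{gamma}) holds with zero right side, and the same proof applies with $\varrho=t-t_0$. \qed

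\begin{lemma}\label{profile}
Assume (H) on $(t_1,t]$, where $t-t_1\ge\lambda(t)/(4K)$. Then at time $t$, for $r\le r_0/2$,
\begin{equation}\label{gexp}
g=\frac{d^4M}{r^4}\,P'+O\Big(\frac{d^2}{\lambda}\Big),\qquad |P'|\lesssim\frac1L.
\end{equation}
\end{lemma}
\pf The function $y_t$ is a bounded variation of type (a), so Lemma \ref{grad}(i) gives $|y_t-P'|\lesssim r^2/\lambda$. By (\ref{ylin}), $(my_r)_r=m\big(P'+O(d^2/\lambda)\big)$. Integrating from $0$ and using $my_r=r^4g/d^4$, we obtain the first formula. Taking $r=\sqrt\lambda/2$ gives the second. \qed

The next lemma says that a very small bubble cannot persist where the background has $Q\neq0$.

\begin{lemma}\label{kick}
Let $u_k$ satisfy (H) on an open interval $I$, with the same constants. Suppose that $\lambda_k\to0$ uniformly and that $y_k\to y$ in $C^1_{\rm loc}((0,r_0)\times I)$. Then for $[s_1,s_2]\subset I$,
$$\lim_{r\to0}\int_{s_1}^{s_2}g(r,t)\,dt=0.$$
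\end{lemma}
\pf We omit the index $k$. Since $\partial_\lambda m=-4\lambda m/d^2$, we have $\int_0^r|m_t||y|\lesssim|\lambda'|$. Multiplying (\ref{ylin}) by $m$ and integrating gives
\begin{equation}\label{flux}
(my_r)(r,t)=\frac{d}{dt}\int_0^rmy+O\big(|\lambda'|+\lambda L+r^2\big).
\end{equation}
Also $\int_0^rm|y|\lesssim\lambda L+r^2$, and $\lambda'\to0$ uniformly on $[s_1,s_2]$ by (\ref{gexp}). For fixed $r>0$, the left side of (\ref{flux}) tends to $g$. Integrating in time and letting $k\to\infty$, we find $|\int_{s_1}^{s_2}g\,dt|\lesssim r^2$. \qed

\section{Structure of singularities}

In this section $u_0\in\cB$ is fixed, $u$ is its classical solution, and $T=T(u_0)$. A {\it nearby solution} is a classical solution whose data lie in a sufficiently small neighborhood of $u_0$ in $\cX$. Constants may depend on $u_0$, but are uniform for nearby solutions.

\begin{proposition}\label{single}
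There are $K$, $r_0$ and $t_1<T<t_*$ such that every nearby solution satisfies (H) on $[t_1,t_*]$ as long as it exists. Such a solution blows up in this interval exactly when its scale $\lambda$ tends to zero.
\end{proposition}
\pf By the bubbling theorem of Qing \cite{Qing} and Ding-Tian \cite{DT}, there are times $s_k\uparrow T$ at which $u(s_k)-u(T)$ equals, up to $o(1)$ in $H^1$ near the origin, a nonempty finite sum of rescaled nonconstant harmonic spheres, each normalized to vanish at infinity. By (\ref{outer}) the bubbles may be centered at the origin. They are therefore equivariant, and their scales are asymptotically separated.

An equivariant bubble has either $y=\text{const}\ne0$ or $y=br^2$ with $b\ne0$. In the first case $Q=0$ and $h$ runs from $-1$ to $1$. In the second case $h$ runs from $1$ to $-1$. Since $|h_r|\le|w||\partial_ru|$, the oscillation of $h$ on an annulus is bounded by a multiple of the energy there. Hence the innermost bubble is of the first kind, and the kinds alternate.

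\medskip
\noindent{\it Claim. There is only one bubble.}

Otherwise let $\mu_k$ be the scale of the second innermost bubble $\omega$, which has $y=br^2$. Put $u_k(x,s)=u(\mu_kx,s_k+\mu_k^2s)$ for $-1\le s\le0$. Then $\iint|\partial_su_k|^2\to0$, and by (\ref{outer}), $u_k\to\omega$ smoothly away from the origin. Since the inner bubble has $Q=0$, the integral $\int_{B_R}|Q_k|^2(0)$ tends to the corresponding integral for $\omega$, which is small for small $R$. By (\ref{Qenergy}), $\int_{B_{R/2}}|Q_k|^2$ is then small on all of $[-1,0]$.

Lemma \ref{Qreg} and Theorem \ref{yreg} give (\ref{gbound}) for $u_k$ on a fixed cylinder about the origin, with $K$ independent of $k$. From $|P_k|\le|y_k(r)|+Kr^2$ we see that $\lambda_k\to0$ uniformly. Lemma \ref{kick} now gives $b=0$, a contradiction. This proves the claim.

\medskip
It follows that $h(r,T)\to1$ as $r\to0$, and that $\int_{B_R}|Q|^2(s_k)<\epsilon_0$ for some $R$ and all large $k$. Fix such a $k$ with $T<s_k+\epsilon_0R^2$. The inequality at time $s_k$ persists for nearby solutions. By Lemma \ref{Qreg}, they satisfy $|Q|\le C_0$ on a fixed neighborhood of $(0,T)$ as long as they exist.

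Choose a small $r_0$ with $h(r_0,T)>\frac12$. By (\ref{outer}), $h(r_0,t)>0$ for nearby solutions and $t$ near $T$. So Theorem \ref{yreg} applies. Since $\lambda(s_k)\to0$ for $u$, and $|P'|\le4K$ for all nearby solutions, we have $\lambda\le r_0^2$ on a short interval $[t_1,t_*]$ around $T$. The last assertion holds because $|\nabla u|\lesssim1/\lambda$, and $|\nabla u|^2=8/\lambda^2$ at the origin. \qed

We use Sturm's theorem in the following form, due to Angenent \cite{A} and Chen-Pol\'a\v cik \cite{CP}. The drift term can be removed by multiplying $f$ by a positive function.

\begin{lemma}\label{sturm}
Let $f(r,t)$ be a smooth radial solution of $f_t=\Delta f+b\,rf_r+cf$ on the closed unit ball of $\R^n$ times an open interval, where $b$ and $c$ are smooth and radial. Assume that $f(1,t)\ne0$ for all $t$. Then the number of zeros of $f(\cdot,t)$ in $[0,1]$ is finite and nonincreasing. It drops across every time at which there is a multiple zero, in particular whenever $f(0,t)=0$.
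\end{lemma}

The function $W=w/r$ solves a linear equation with real coefficients,
\begin{equation}\label{Weq}
W_t=W_{rr}+\frac3rW_r+|\nabla u|^2W,\qquad W(1,t)=w_b\neq0.
\end{equation}
Also $y=SW/2$, so that $\varphi(t)=\arg W(0,t)$.

\begin{lemma}\label{phase}
For the solution $u$, the limit $\varphi_T=\lim_{t\uparrow T}\varphi(t)$ exists. Moreover, there is $t_2\in(t_1,T)$ with the following property. For every $\delta>0$ there are $\epsilon>0$ and a neighborhood of $u_0$ such that, if a solution with data in this neighborhood has $|\varphi-\varphi_T|\le2\epsilon$ on an interval $I\subset(t_2,t_*]$, then $\int_I|\varphi'|\le\delta$.
\end{lemma}
\pf By Lemma \ref{sturm} we can choose $t_2$ so that $\re(\bar w_bW)(\cdot,t_2)$ has only simple zeros. Then $[0,1]$ is covered by closed intervals $I_1,\dots,I_n$, on each of which either $W(\cdot,t_2)$ or $W_r(\cdot,t_2)$ has no zero. Let $\theta_j$ be the argument of that function on $I_j$. The functions $\theta_j$ are also defined for nearby solutions, and depend continuously on the data in $C^1$.

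Apply Lemma \ref{sturm} to $\im(e^{-i\beta}W)$, for $\beta\not\equiv\arg w_b$ modulo $\pi$. The number of times $t>t_2$ with $\varphi(t)\equiv\beta$ modulo $\pi$ is at most the number of zeros of this function at time $t_2$. By Rolle's theorem, it is at most
$$n+\sum_j\#\{r\in I_j:\ \theta_j(r)\equiv\beta\ \text{ mod }\pi\}.$$
Integrate over $\beta$ in a closed interval $J$ with $|J|\le\pi$. The area formula gives
$$\int_{\{t>t_2,\ \varphi\in J+\pi\mathbb Z\}}|\varphi'|\,dt\le n|J|+\sum_j\int_{\{\theta_j\in J+\pi\mathbb Z\}}|\theta_j'|\,dr.$$
Taking $|J|=\pi$ shows that $\varphi$ has bounded variation, so $\varphi_T$ exists. The right side is upper semicontinuous in the data. For $u$ itself it tends to zero as $J$ shrinks to $\{\varphi_T\}$, because $\theta_j'=0$ almost everywhere on a level set of $\theta_j$. \qed

Fix two independent real linear functionals $\ell_1,\ell_2$ on $\C$ with $\ell_i(w_b)=1$. For a nearby solution, let $A>0$ solve the differential equation in (\ref{Weq}) for $t\ge t_1$, with
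$$A(1,t)=1,\qquad A(r,t_1)=1+C_1(1-r^2).$$
Here $C_1$ is so large that $A>\ell_i(W)$ at time $t_1$ for $r<1$. Define
$$Y_i(t)=\frac{\ell_i(W(0,t))}{A(0,t)},\qquad \mu=|Y_1|+|Y_2|.$$

\begin{lemma}\label{scale}
There are $t_3\in(t_1,T)$ and $Z\in\mathbb N$ such that, for every nearby solution,\\
(i) $Y_1$ and $Y_2$ are uniformly bounded, and each $Y_i'$ has at most $Z$ zeros between $t_3$ and the lifespan; and\\
(ii) on $[t_3,t_*]$, as long as the solution exists, $\mu\approx\lambda$ and $|P'|\lesssim|Y_1'|+|Y_2'|+\lambda L$.\\
In particular, for $u$ we have $\lambda(t)\lesssim\lambda(s)$ whenever $s\le t<T$ and $s$ is close to $T$.
\end{lemma}
\pf (i) The quotient $F=\ell_i(W)/A$ solves $F_t=F_{rr}+(3/r+2A_r/A)F_r$. It is bounded by the maximum principle. Also $F\le1=F(1,t)$, so $F_r(1,t)>0$ by Hopf's lemma. Thus $f=F_r/r$ satisfies the assumptions of Lemma \ref{sturm} with $n=6$, and $Y_i'=4f(0,\cdot)$. Choose $t_3$ so that, for $u$ and for $i=1,2$, the function $f(\cdot,t_3)$ has only simple zeros. Their number is the same for nearby solutions, and (i) follows.

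(ii) Since $\bar yy_r^2=2\re(\bar yy_r)y_r-y|y_r|^2$, the equation (\ref{yeq}) says that $y$ solves the real linear equation
\begin{equation}\label{aeq}
a_t=a_{rr}+\Big(\frac3r-\frac{2S_r}{S}\Big)a_r+\frac{2r^2|g|^2}{S}\,a.
\end{equation}
Multiplication by $S/2$ transforms (\ref{Weq}) into an equation with the same drift, which $y$ also solves. The two potentials therefore agree, and $a=SA/2$ solves (\ref{aeq}).

The potential in (\ref{aeq}) is bounded. Interpolate between $S/2$ and $1$ on $[r_0/2,r_0]$, and multiply $A$ by the resulting positive function. By (\ref{outer}), the product solves an equation with bounded potential on all of $[0,1]$. The maximum principle gives $a\approx1$. Since $\ell_i(P)=a(0,t)Y_i$, it remains to show that $|a_t(0,t)|\lesssim L$.

We have $a_t(0,t)=4a_{rr}(0,t)$. Regard the last term of (\ref{aeq}) as a bounded source, and use Duhamel's formula on $[0,r_0]\times[t_1,t]$. By Lemma \ref{grad}(iii), the initial and boundary values contribute $O(1)$ to $a_{rr}(0,t)$, and the source at time $s$ contributes $O(1/(t-s))$. So the times $s\le t-\lambda(t)^2$ contribute $O(L)$. The remaining times produce a function of size $O(\lambda^2)$. Its second derivative at $(0,t)$ is $O(1)$ by the Schauder estimate at scale $\lambda$.

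Finally, for $u$ the functions $Y_i$ are monotone near $T$ and tend to zero. So $\mu$ decreases there. \qed

\section{Proof of Theorem \ref{generic}}

The main step is to show that a displacement of $P$ perpendicular to itself is preserved.

\begin{proposition}\label{transversal}
For every $C_2$ there is $\delta>0$, depending only on $C_2$ and the constants of \S3, with the following property. Assume that (H) and (\ref{gexp}) hold on $[t_0,t']$, and that
\begin{equation}\label{small}
t'-t_0\le\delta,\qquad \int_{t_0}^{t'}|\varphi'|\le\delta,\qquad L\ge\frac1\delta,\qquad L(s)\le2L(t)\ \text{ for }s\le t.
\end{equation}
Let $\zeta$ be a variation of type (a) which satisfies, at time $t_0$,
\begin{equation}\label{data}
|e^{-i\varphi}\zeta-i|\le\delta\ \text{ on }[0,r_0/2],\qquad |\zeta_r|\le C_2r\ \text{ on }[0,r_0],\qquad \|\psi\|_{C^2(\{r\ge r_0/4\})}\le C_2.
\end{equation}
Then
\begin{equation}\label{cone}
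|e^{-i\varphi(t)}\zeta(0,t)-i|\le\tfrac12\qquad\text{on }[t_0,t'].
\end{equation}
\end{proposition}
\pf Write $\zeta=e^{i\varphi}(\eta+i\xi)$, and let $X=1+\sup|\zeta|$, the supremum being over $[0,r_0/2]\times[t_0,t']$. By (\ref{far}) and Lemma \ref{grad}(ii),
\begin{equation}\label{zr}
|\zeta_r|\lesssim\frac{Xr}{\lambda+r^2}\ \ \text{ for }r\le\frac{r_0}2,\qquad |\eta|+|\xi-1|\lesssim\sqrt\delta X\ \ \text{ at }r=\frac{r_0}2.
\end{equation}
Inserting (\ref{gexp}) and (\ref{zr}) into (\ref{zeq}) gives $\zeta_t=\cL\zeta+8\lambda\eta P'M/r^2+O(X)$. Since $P'=e^{i\varphi}(\lambda'+i\lambda\varphi')$ and $\lambda^2M/r^2\lesssim1$, we obtain
\begin{align}
\xi_t&=\cL\xi+O\big((1+|\varphi'|)X\big),\label{xi}\\
\eta_t&=\cL\eta+\frac{8\lambda\lambda'M}{r^2}\,\eta+O\big((1+|\varphi'|)X\big).\label{eta}
\end{align}

\noindent{\it Step 1. The perpendicular component.} The maximum principle for (\ref{xi}) gives $|\xi-1|\lesssim\sqrt\delta X$.

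\medskip
\noindent{\it Step 2. The parallel component at the origin.} The supremum of the potential in (\ref{eta}) has size $|\lambda'|/\lambda$, which is not uniformly integrable in time. We use instead the identity
\begin{equation}\label{cancel}
\partial_\lambda m+\frac{8\lambda mM}{r^2}=-\frac{4\lambda m}{d^2}+\frac{8\lambda rM}{d^4}=-\partial_r\Big(\frac{4\lambda M}{d^2}\Big).
\end{equation}
Let $\chi$ be a cut-off function equal to $1$ on $[0,r_0/4]$ and supported in $[0,r_0/2)$. Kato's inequality, (\ref{eta}) and (\ref{cancel}) give
$$\frac{d}{dt}\int\chi m|\eta|\,dr\le\lambda'\int\frac{4\lambda M}{d^2}\,\partial_r(\chi|\eta|)\,dr+CL(1+|\varphi'|)X.$$
By (\ref{zr}) and (\ref{gexp}), the first term on the right is at most
$$C|\lambda'|LX\int_0^{r_0}\frac{r\,dr}{d^2}\lesssim|\lambda'|L^2X\lesssim LX.$$
Integrating in time and using (\ref{small}) and (\ref{data}), we find $\int\chi m|\eta|\,dr\lesssim\delta L(t)X$. On the other hand, $|\eta(r,t)-\eta(0,t)|\lesssim Xr^2/\lambda$ by (\ref{zr}). Averaging this over $[0,\sqrt\lambda/4]$ with the weight $m$ gives
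\begin{equation}\label{average}
|\eta(0,t)|\lesssim\frac1L\Big(\int\chi m|\eta|\,dr+X\Big)\lesssim\delta X.
\end{equation}

\noindent{\it Step 3. Conclusion.} For $r^2\le\sqrt\delta\lambda$, (\ref{zr}) and (\ref{average}) give $|\eta|\lesssim\sqrt\delta X$. For $r^2\ge\sqrt\delta\lambda$, the potential in (\ref{eta}) is $O(\delta^{-1/2})$, because $|\lambda'|M\lesssim1$. Since $t'-t_0\le\delta$, the maximum principle in this region also gives $|\eta|\lesssim\sqrt\delta X$. Altogether $|e^{-i\varphi}\zeta-i|\le C\sqrt\delta X$ on $[0,r_0/2]\times[t_0,t']$. For small $\delta$ this implies first $X\le3$, and then (\ref{cone}). \qed

Next we show that the variation in (\ref{data}) can be produced at time zero. Let $\mathcal D$ be a countable set of smooth compactly supported equivariant maps $B\to\R^3$, dense in $L^2$ among equivariant maps.

\begin{lemma}\label{dense}
Let $v\in\cU$, let $u$ be the solution with data $\Pi(v)$, and let $0<t_0<T(\Pi(v))$. Then every smooth compactly supported equivariant tangent field $\psi_*$ along $u(t_0)$ is a $C^4$ limit of fields $\psi(t_0)$, where $\psi$ solves the linearized flow and $\psi(0)\in d\Pi_v(\mathcal D)$.
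\end{lemma}
\pf The linearized flow is $D_t\psi=\mathcal J\psi$ with zero boundary values, where $\mathcal J$ is the Jacobi operator along $u(t)$. It is bounded on equivariant tangent fields in $L^2$. For $0<s<t_0$, we claim that its solution operator from time $0$ to time $s$ has dense range. A field orthogonal to the range is the value at time $s$ of a solution of $-D_t\phi=\mathcal J\phi$ with $\phi(0)=0$. Such a solution satisfies
$$\|\phi_t+\Delta\phi\|_{L^2}\le C\big(\|\nabla u\|_{L^\infty}+\|\partial_tu\|_{L^4}+\|\nabla u\|_{L^8}^2\big)\|\phi\|_{H^1}.$$
The factor in parentheses belongs to $L^2(0,s)$. Under this condition the classical backward uniqueness theorem (see \cite{Gh}) gives $\phi\equiv0$, which proves the claim.

Now start the linearized flow at time $s$ from the tangential projection of $\psi_*$. As $s\uparrow t_0$, its value at $t_0$ tends to $\psi_*$ in $C^4$. For fixed $s$, the solution operator from $s$ to $t_0$ is continuous from $L^2$ to $C^4$. Since $d\Pi_v(\mathcal D)$ is dense in $L^2$, the lemma follows. \qed

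\noindent{\bf Proof of Theorem \ref{generic}}. We write $T_v,\lambda_v,\varphi_v,L_v$ for the quantities belonging to the data $\Pi(v)$.

\medskip
\noindent{\it Step 1. A countable decomposition.} Consider tuples $(\alpha,\epsilon,t_0,t^*,\kappa,\psi_0,\cV)$. The first five entries are rational, with $0<\epsilon<1$, $0<t_0<t^*$ and $\kappa>0$. The map $\psi_0$ belongs to $\mathcal D$, and $\cV$ is a ball from a countable base of $\cU$. Call a tuple {\it admissible} if the following hold for every $v\in\cV$.
\begin{itemize}
\item[(a)] $T_v>t_0$, and (H) holds with $L_v\ge5$ on $[t_0,t^*]$ as long as the solution exists. Also $|\varphi_v(t_0)-\alpha|<\epsilon$, and $L_v(t_0)$ varies by less than $1$ on $\cV$.
\item[(b)] Let $t'<\min\{T_v,t^*\}$. Suppose that on $[t_0,t']$ we have $|\varphi_v-\alpha|\le\epsilon$, and $L_v(s)\le2L_v(t)$ for $s\le t$. Then (\ref{cone}) holds for the derivative of the solution with respect to $v$ in every direction $\psi_1$ with $\|\psi_1-\psi_0\|_{H^2}\le\kappa$.
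\end{itemize}
For an admissible tuple, let $F$ be the set of $v\in\cV$ such that $T_v<t^*$ and, on $[t_0,T_v)$,
$$|\varphi_v-\alpha|\le\frac\epsilon2,\qquad L_v(s)\le\frac32L_v(t)\ \text{ for }s\le t.$$

Every $v\in\Pi^{-1}(\cB)$ lies in one of these countably many sets. To see this, take $K$ and $r_0$ from Proposition \ref{single}. Let $\chi_0$ be a cut-off function equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. The field $\psi_*$ corresponding to $\zeta=ie^{i\varphi(t_0)}\chi_0$ satisfies (\ref{data}) with strict margins, for a constant $C_2$ independent of $t_0$. Take $\delta$ from Proposition \ref{transversal}, then $\epsilon$ from Lemma \ref{phase}, and then $\alpha$ with $|\alpha-\varphi_T|<\epsilon/4$.

Next take $t_0<T_v<t^*$ very close to $T_v$. The two inequalities defining $F$ then hold by Lemmas \ref{phase} and \ref{scale}. Since $|P'|\le4K$, the scale $\lambda$ is as small as we wish on $[t_0,t^*]$ for all data close enough to $v$. So Lemmas \ref{profile} and \ref{phase} supply (\ref{gexp}) and (\ref{small}) under the assumptions of (b). Finally, choose $\psi_0$ by Lemma \ref{dense}, and choose $\kappa$ and $\cV\ni v$ so small that (a) and (\ref{data}) hold. Proposition \ref{transversal} gives (b).

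\medskip
\noindent{\it Step 2. No two points of $F$ differ by $\sigma_1\psi_1$, where $\sigma_1>0$ and $\|\psi_1-\psi_0\|_{H^2}\le\kappa$.}

Suppose that the endpoints of the segment $v_\sigma=v_0+\sigma\psi_1$, $0\le\sigma\le\sigma_1$, lie in $F$. The segment lies in $\cV$, and we index its solutions by $\sigma$. By lower semicontinuity, $\hat T=\min_\sigma T_\sigma$ is attained, and $t_0<\hat T<t^*$. We claim that for all $\sigma$ and all $t\in[t_0,\hat T)$,
\begin{equation}\label{boot}
|\varphi_\sigma(t)-\alpha|\le\epsilon,\qquad |L_\sigma(t)-L_0(t)|\le1.
\end{equation}
This holds at $t_0$ by (a). If it holds on $[t_0,t']$, then for $s\le t$ in this interval,
$$L_\sigma(s)\le\tfrac32L_\sigma(t)+\tfrac52\le2L_\sigma(t).$$
So (b) applies. Since $e^{-i\varphi}\partial_\sigma P=\partial_\sigma\lambda+i\lambda\partial_\sigma\varphi$, it gives
\begin{equation}\label{turn}
\partial_\sigma\varphi_\sigma\ge\frac1{2\lambda_\sigma}\ge|\partial_\sigma L_\sigma|.
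\end{equation}
Thus $\varphi_\sigma$ lies between $\varphi_0$ and $\varphi_{\sigma_1}$, hence within $\epsilon/2$ of $\alpha$. Also $|L_\sigma-L_0|\le\varphi_{\sigma_1}-\varphi_0\le\epsilon<1$. Both inequalities in (\ref{boot}) are improved, and the claim follows by continuity.

One of the scales $\lambda_\sigma(t)$ tends to zero as $t\uparrow\hat T$. By (\ref{boot}), all of them do so uniformly. Then (\ref{turn}) gives
$$\epsilon\ge\varphi_{\sigma_1}(t)-\varphi_0(t)\ge\int_0^{\sigma_1}\frac{d\sigma}{2\lambda_\sigma(t)}\longrightarrow\infty,$$
which is a contradiction.

\medskip
\noindent{\it Step 3. Conclusion.} Write the difference of two points of $F$ as $\sigma\psi_0+p$, with $p$ orthogonal to $\psi_0$ in $H^2$. By Step 2, $|\sigma|\le\|p\|_{H^2}/\kappa$. Hence $F$ is a Lipschitz graph in the direction $\psi_0$ over a subset of a hyperplane, and the function defining it extends to the whole hyperplane. This proves the first assertion.

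Let $\psi^1,\psi^2,\dots\in\mathcal D$ be the directions of the resulting hypersurfaces, and let $u_0\in\cX$. Put $\psi=\sum_jc_j\omega_j\psi^j$, where the $\omega_j$ are independent and uniformly distributed on $[-1,1]$. We take the numbers $c_j>0$ so small that the series converges in $C^\infty$ and is small there. Each hypersurface meets a line in its own direction at most once. By Fubini's theorem, $u_0+\psi$ almost surely lies on none of them. This proves the last assertion, and the density of $\cX\setminus\cB$. Finally, $\cX\setminus\cB=\bigcap_n\{T>n\}$ is a $G_\delta$ set. \qed

\section{Proof of Theorem \ref{continuation} and Corollary \ref{unique}}

Let $u_0\in\cB$ and $T=T(u_0)$. Let $u_j$ be global smooth solutions whose data tend to $u_0$. They exist by Theorem \ref{generic}. By Proposition \ref{single}, the functions $y_j$ are uniformly Lipschitz on $[0,r_0]\times[t_1,t_*]$. So a subsequence converges to a limit $u$ on $B\times[0,t_*]$ that extends the classical solution. The convergence is smooth for $t>0$, except at the points $(0,t)$ where the limiting scale $\lambda(t)$ vanishes. We call $u$ a {\it limit solution}.

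\begin{lemma}\label{emerge}
For a limit solution there is $T'>T$ such that (H) holds on $(T,T']$. On this interval there is a smooth nondecreasing function $\mu$ with
\begin{equation}\label{mu}
\mu\approx\lambda,\qquad |P'|\lesssim\mu'+\lambda L.
\end{equation}
\end{lemma}
\pf By Lemma \ref{scale}(i) and Helly's theorem, we may assume that the functions $Y_i$ of $u_j$ converge pointwise to piecewise monotone functions with finitely many pieces. By Lemma \ref{scale}(ii), the common zeros of the limits in $[t_3,t_*]$ are the zeros of $\lambda$. So these zeros form a finite union of points and intervals.

Suppose that $\lambda=0$ on an open interval. There $|y|\lesssim r^2$ and $|g|\le K$, so $u$ has bounded gradient and extends smoothly across the origin. Since $y=SW/2$, we have $g(0,t)=W(0,t)$. Lemma \ref{kick} gives $W(0,t)=0$ on the whole interval. This contradicts Lemma \ref{sturm} for $\re(\bar w_bW)$.

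Hence $T$ is an isolated zero of $\lambda$. Just after $T$, the limits $Y_i$ are smooth and monotone, and they tend to zero as $t\downarrow T$. Now (\ref{mu}) follows from Lemma \ref{scale}(ii). \qed

\begin{proposition}\label{same}
Any two limit solutions $u$ and $\tilde u$ with the same data agree for a short time after $T$.
\end{proposition}
\pf Put $\zeta=y-\tilde y$, which vanishes at time $T$. Let $X(t)$ be the supremum of $|\zeta|$ over $[0,r_0/2]\times[T,t]$.

\medskip
\noindent{\it Step 1. The two bubbles agree to leading order: $|P-\tilde P|=o(\lambda)$ as $t\downarrow T$.}

Fix a small $\epsilon>0$ and a time $t'=T+\tau$ with $\tau$ small. Set
$$\Lambda=\max_{[T,t']}(\lambda+\tilde\lambda),\qquad R=\epsilon\sqrt\Lambda,\qquad \ell=\log(R/\Lambda).$$
By (\ref{mu}), $\Lambda\approx\lambda(t')+\tilde\lambda(t')$. For fixed $\epsilon$ and small $\tau$ we have $\ell\approx\log(1/\Lambda)$. The constants in this step do not depend on $\epsilon$ or $\tau$.

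For $r\lesssim\sqrt\Lambda$, (H) gives $|\zeta|+r|\zeta_r|\lesssim\Lambda$. For $r\ge\sqrt\Lambda$ we have $|y|+|\tilde y|\lesssim r^2$, and (\ref{yeq}) gives
$$\zeta_t=\zeta_{rr}-\zeta_r/r+O(|\zeta|+r|\zeta_r|).$$
The maximum principle for $|\zeta|^2$ and (\ref{far}) imply $X(t')\lesssim\Lambda+\sqrt\tau X(t')$. Hence $X(t')\lesssim\Lambda$, and local gradient estimates give $r|\zeta_r|\lesssim\Lambda$. Using (\ref{yeq}) directly for $R\le r\le\sqrt\Lambda$, we obtain on $[R,r_0/2]\times[T,t']$
\begin{equation}\label{G}
\zeta_t=r\Big(\frac{\zeta_r}r\Big)_r+G,\qquad |G|\lesssim\frac{\Lambda^2}{r^2}+\Lambda,\qquad \int_R^{r_0/2}|G|\frac{dr}r\lesssim\Lambda(\ell+\epsilon^{-2}).
\end{equation}

Next we derive a boundary condition at $r=R$ from (\ref{flux}). At $r=R$ we have $my_r=g+O(\Lambda\epsilon^{-2})$. Since $\lambda\log(\Lambda/\lambda)\le\Lambda$,
$$\int_0^Rmy=M(R)P+O(R^2)=\ell P+O(\Lambda).$$
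By (\ref{mu}), $\int_T^{t'}|\lambda'|\lesssim\Lambda(1+\tau\ell)$. The same estimates hold for $\tilde y$, and $\zeta(R,t)=P-\tilde P+O(\epsilon^2\Lambda)$. Integrating (\ref{flux}) in time and subtracting, we find
\begin{equation}\label{bc}
\int_T^t\frac{\zeta_r(R,s)}R\,ds=\ell\,\zeta(R,t)+k(t),\qquad |k|\lesssim\Lambda\big(1+\epsilon^2\ell+\tau(\ell+\epsilon^{-2})\big),\qquad k(T)=0.
\end{equation}

We estimate the solution of (\ref{G}) and (\ref{bc}) by duality. Let $\Psi(r,s)$ solve
$$\Psi_s=r\Big(\frac{\Psi_r}r\Big)_r,\qquad \ell\,\Psi_s(R,s)=\frac{\Psi_r(R,s)}R,\qquad \Psi(r_0/2,s)=0,$$
with initial value $1$ at $r=R$ and $0$ for $r>R$. This is the symmetric Markov semigroup of the form $\int\Psi_r^2\,dr/r$ on $L^2(\ell\delta_R+dr/r)$, applied to the indicator function of the point $R$. Hence $0\le\Psi\le1$, and so $|\Psi_r(r_0/2,s)|\lesssim1$. By the spectral theorem, $\Psi(R,s)$ is nonincreasing in $s$. Evaluate $\Psi$ at $s=t'-t$. Integration by parts gives
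$$\frac d{dt}\Big(\ell\,\zeta(R)\Psi(R)+\int_R^{r_0/2}\zeta\Psi\frac{dr}r\Big)=-k'\Psi(R)+\int_R^{r_0/2}G\Psi\frac{dr}r+O(\Lambda).$$
By the monotonicity of $\Psi(R,\cdot)$, we have $|\int_T^{t'}k'\Psi(R)\,dt|\le2\sup|k|$. Integrating over $[T,t']$ and dividing by $\ell$, we conclude that
$$|P-\tilde P|(t')\lesssim\Lambda\big(\ell^{-1}+\epsilon^2+\tau\epsilon^{-2}\big).$$
Letting first $\tau\to0$ and then $\epsilon\to0$ completes Step 1.

\medskip
\noindent{\it Step 2. A Gronwall argument.} By Step 1, $\zeta$ is a variation of type (b) shortly after $T$. Since $\lambda\le4K(t-T)$, Lemma \ref{profile} applies to both solutions. Lemma \ref{grad}(i) with $t_0\downarrow T$, (\ref{far}), and the local gradient estimate give
$$|\zeta_r|\lesssim\frac{X(t)\,r}{\lambda+r^2}\qquad\text{for }r\le r_0/2.$$
With $\chi$ as in the proof of Proposition \ref{transversal}, put
$$N(t)=\sup_{T<s\le t}\int\chi m|\zeta|(r,s)\,dr.$$
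Since $X\lesssim\lambda$, we have $N\lesssim\lambda L$.

As in (\ref{average}), $|\zeta(0,s)|\lesssim(N(s)+X(s))/L(s)$. By (\ref{mu}), $L(t)\lesssim L(s)$ for $s\le t$. For $r\le\epsilon\sqrt\lambda$ we have $|\zeta-\zeta(0,\cdot)|\lesssim\epsilon^2X$. For $r\ge\epsilon\sqrt\lambda$, (\ref{zeq}) reads $\zeta_t=\cL\zeta+O(\epsilon^{-2}X)$. The maximum principle and (\ref{far}) therefore give
$$X(t)\lesssim\frac{N(t)}{L(t)}+\Big(\frac1{L(t)}+\epsilon^2+\frac{t-T}{\epsilon^2}+\sqrt{t-T}\Big)X(t).$$
Fixing a small $\epsilon$, we obtain $X\lesssim N/L$ for $t$ close to $T$.

Now $\int|m_t|\,dr\le|\lambda'|/\lambda$. Also, by (\ref{gexp}) for $\tilde u$,
$$\int_0^{r_0/2}m\,\frac{\lambda r^2}{d^4}|\tilde g|\,dr\lesssim\frac{|\tilde P'|}\lambda+L.$$
So Kato's inequality for (\ref{zeq}) yields, almost everywhere,
$$N'\lesssim\Big(L+\frac{|P'|+|\tilde P'|}{\lambda}\Big)X\lesssim\Big(1+\frac{\mu'}{\mu\log(1/\mu)}+\frac{\tilde\mu'}{\tilde\mu\log(1/\tilde\mu)}\Big)N,$$
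where we used (\ref{mu}) and $\lambda\approx\tilde\lambda$. Integrating from $s$ to $t$, we get
$$N(t)\lesssim L(s)^CN(s)\lesssim\lambda(s)L(s)^{C+1}\longrightarrow0\qquad\text{as }s\downarrow T.$$
Thus $\zeta=0$ on $[0,r_0/2]$. Uniqueness for the regular problem on $\{r\ge r_0/4\}$ gives $u=\tilde u$. \qed

\noindent{\bf Proof of Theorem \ref{continuation}}. Let $u_0\in\cB$ and $T_1=T(u_0)$. Fix a limit solution, smooth on $(T_1,T']$. By Proposition \ref{same} and the uniqueness of classical solutions, every limit solution agrees with it up to time $T'$. Hence every sequence $u_j$ of global smooth solutions with data tending to $u_0$ converges to it on $[0,T']$, without passing to a subsequence.

At time $T'$ the convergence is smooth, so we may repeat the argument from there. This defines $\bar u$ through successive singular times $T_1<T_2<\cdots$.

There are only finitely many such times. Indeed, keep the functions $A$ and $Y_i$ of $u_j$ that were introduced before $T_1$. By Lemma \ref{scale}(i), a subsequence of the $Y_i$ converges on $[t_3,\infty)$ to functions with finitely many monotone pieces. The maximum principle keeps $A$ between positive constants on each compact interval of regular times. The argument of Lemma \ref{scale}(ii) carries these bounds across each $T_k$, and gives $\mu\approx\lambda$ near $T_k$, uniformly in $j$. So every $T_k$ is an isolated common zero of the two limit functions, and there can be only finitely many of these. Thus $\bar u$ is defined for all time, and (ii) holds.

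The energy identity for $u_j$ makes the sequence equicontinuous with values in $L^2$. So $u_j\to\bar u$ in $C_{\rm loc}([0,\infty),L^2)$. The same convergence holds when $u_0\notin\cB$, by continuous dependence. A map into a metric space that is defined on a dense set, and has a limit at every point, has a unique continuous extension. This proves the first assertion.

Since $e(u)=\frac12|Q|^2-u\cdot(\partial_1u\times\partial_2u)$, a smooth equivariant map with $h(0)=-1$ satisfies
$$\int_{B_r}e(u)=\frac12\int_{B_r}|Q|^2+2\pi\big(1+h(r)\big).$$
Near $(0,T_k)$ the field $Q$ is bounded, and $h(r,T_k)\to1$ as $r\to0$. Therefore
$$e(\bar u(t))\,dx\ \rightharpoonup\ e(\bar u(T_k))\,dx+4\pi\delta_0$$
as $t\to T_k$ from either side. The equation, the energy identity, and (\ref{suitable}) with equality hold classically between the singular times. Since $\bar u$ is continuous in $L^2$ and the two limits of the energy measure agree, they hold across the $T_k$ as well. This proves (i) and (iii).

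Finally, for $t>T_1$ Struwe's solution has energy at most $E(\bar u(T_1))$, whereas $E(\bar u(t))\to E(\bar u(T_1))+4\pi$ as $t\downarrow T_1$. So the two solutions differ. Struwe's solution is the classical one for data outside $\cB$, and it is therefore discontinuous at $u_0$. \qed

\noindent{\bf Proof of Corollary \ref{unique}}. If $u_0\in\cB$, then Struwe's solution and $\bar u$ are two different suitable solutions.

Let $u_0\notin\cB$, let $u$ be the smooth solution, and let $v$ be any suitable solution. Suppose that $v=u$ on $[0,t_0]$ for some $t_0\ge0$. Then $E(v(t))\le E(u(t_0))$ for almost every $t>t_0$. By Freire's local theorem \cite{Freire}, a weak solution whose energy does not exceed its initial energy agrees with Struwe's solution for a short time. So $v=u$ beyond $t_0$. The set of such $t_0$ is also closed, and hence $v\equiv u$. \qed

\end{document}
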